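\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb, enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\suf}{\mathrm{suf}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\tr}{tr}

\title{The Resolution Property for Arithmetic Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

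\begin{document}
\maketitle

\begin{abstract}
We prove that on a normal separated scheme of dimension three, flat and of finite type over $\ZZ$, every coherent sheaf is a quotient of a vector bundle. This answers Totaro's question for these schemes. More generally, the result holds for every separated flat model of a geometrically integral surface over a ring of integers of a global field. No assumption is made on the singularities or on the existence of line bundles. The proof studies a moduli stack of sheaves on the fibers. We find one smooth component that contains vector bundles in every residue characteristic, and apply a local-global principle for integral points.
\end{abstract}

\section{Introduction}
Let $X$ be a separated Noetherian scheme. It has the \emph{resolution property} if each coherent sheaf on $X$ is a quotient of a vector bundle. Totaro \cite{Tot} asks whether this is always so. Gross \cite{Gro} proved that it is when $X$ is a surface. If $X$ is instead a family of surfaces over a Dedekind domain, then his theorem applies to each fiber, and two problems remain.
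\begin{enumerate}[label = \Roman*.]
	\item One has to pass from a fiber to a neighborhood of it. Vector bundles on a surface are usually obstructed, and so are their maps to a given sheaf.
	\item One has to pass from neighborhoods of the individual fibers to all of $X$. The bundles found near different fibers have no reason to agree on the generic fiber.
\end{enumerate}

We solve I for every flat family, and II over arithmetic bases when the generic fiber is geometrically integral. In both steps it pays to allow sheaves with mild point singularities, and to remember the map to the sheaf that is to be resolved.

\begin{definition}[cf.\ Definition \ref{def_cover}]
	Let $G$ be a coherent sheaf on a proper surface. A \emph{cover} of $G$ is a surjection $F\to G$ together with a trivialization of $\det F$, where
	\begin{enumerate}[label = \roman*)]
		\item all stalks of $F$ have projective dimension at most one, and
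		\item $F$ is locally free outside a finite set.
	\end{enumerate}
\end{definition}

Every cover becomes unobstructed once it has been modified at enough points. This settles I.

\begin{thm}[cf.\ \S\ref{subsec_local}]\label{thm_local}
	Let $R$ be a henselian discrete valuation ring. Let $X$ be a separated flat $R$-scheme of finite type whose generic fiber has dimension at most two. Then $X$ has the resolution property.
\end{thm}

The main result concerns II. By an \emph{arithmetic ring} we mean the ring of $\Sigma$-integers of a global field, for a finite nonempty set $\Sigma$ of places containing the archimedean ones. Examples are $\ZZ$ and $\mathbb{F}_q[t]$.

\begin{thm}[cf.\ \S\ref{subsec_global}]\label{thm_main}
	Let $R$ be an arithmetic ring. Let $X$ be a separated flat $R$-scheme of finite type whose generic fiber is geometrically integral of dimension at most two. Then $X$ has the resolution property.
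\end{thm}

The generic fiber need not be normal or quasi-projective, and the closed fibers may be reducible and non-reduced. For normal schemes over $\ZZ$, the hypothesis on the generic fiber disappears.

\begin{cor}\label{cor_normal}
	Let $X$ be a normal separated scheme of dimension at most three, flat and of finite type over $\ZZ$. Then $X$ has the resolution property. In particular, $X$ is the quotient of a quasi-affine scheme by a free action of some $\operatorname{GL}_n$.
\end{cor}

\begin{rem}
	Line bundles do not suffice in Theorem \ref{thm_main}, even if the generic fiber is smooth and projective. Take two disjoint rulings $C_1,C_2$ in one closed fiber of $\PP^1_\ZZ\times\PP^1_\ZZ$. Pinch along a map $C_1\sqcup C_2\to \PP^1$ of degree one on $C_1$ and degree two on $C_2$, as in \cite{Fer}. The result is a proper flat model of a smooth quadric. A line bundle on it has the same degree on $C_1$ and $C_2$, so this degree is zero. Hence the model has no ample family of line bundles.
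\end{rem}

\paragraph{Background.}
The resolution property holds for schemes with an ample family of line bundles, and so for regular separated Noetherian schemes \cite[II.2.2]{SGA6}. For singular schemes, the first general result was obtained by Schr\"oer and Vezzosi \cite{SV}, who treated normal surfaces. Gross \cite{Gro} removed normality, and also covered two-dimensional schemes proper over an excellent ring. Thus arithmetic surfaces were known, and Corollary \ref{cor_normal} is the next dimension.

Our method comes from the moduli theory of sheaves on smooth projective surfaces. That point modifications remove obstructions, and that the modified sheaves deform to vector bundles, goes back to Artamkin \cite{Art}. Joining two sheaves by a family and then modifying the entire family is a standard step in proofs of asymptotic irreducibility; see Gieseker--Li \cite{GL} and O'Grady \cite{OG}. Lieblich \cite{Lie_PI} used geometrically irreducible components of this kind to produce sheaves over finite fields. Here we need these ideas without a polarization, without stability and without reducedness, so we prove the required versions directly. The arithmetic input is Rumely's local-global principle \cite{Rum}, in the form for algebraic stacks due to Moret-Bailly \cite{MB}.

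\paragraph{Structure of the paper.}
In \S\ref{sec_moduli} we define the stack of covers, find smooth points on it, and compare the components that contain them. In \S\ref{sec_res} we deduce the results stated above. The facts about a single surface that are used along the way are gathered in \S\ref{sec_prelim}. The most substantial one is Proposition \ref{prop_connect}, which is needed only in \S\ref{subsec_comp}.

\paragraph{Relation to other work.}
The published results on singular threefolds that we know of give less than the resolution property. Mathur and Schr\"oer \cite{MS} prove it for reduced separated excellent schemes after removing a closed subset of codimension at least three. On a threefold this leaves finitely many points, and Theorem \ref{thm_main} says that for the schemes considered here none of them has to be removed. Perling and Schr\"oer \cite{PS} construct nontrivial vector bundles on proper toric threefolds and certain other schemes.

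\paragraph{Further directions.}
We do not settle Totaro's question for threefolds in general. Over a complex curve, our argument still produces a smooth stack with geometrically irreducible generic fiber that meets every fiber. However, the local-global principle is not available there. A geometrically reducible generic fiber causes a different difficulty: the number of modifications must then be matched on each of its components, and different primes may impose incompatible conditions.

\paragraph{Notations and Conventions.}
\begin{itemize}
	\item Vector bundles are locally free sheaves of finite rank.
	\item $R$ is a Dedekind domain with fraction field $K$. Subscripts denote base change.
	\item The letters $k$ and $\Omega$ stand for algebraically closed fields.
	\item The rank and determinant of a sheaf that locally has a finite free resolution are those of the associated perfect complex.
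\end{itemize}

\section{Preliminaries}\label{sec_prelim}

\subsection{Two known theorems}

\begin{thm}[Gross \cite{Gro}]\label{thm_gross}
	A proper scheme of dimension at most two over a field has the resolution property.
\end{thm}

The next statement is the case without local conditions of the main theorem of \cite{MB}.

\begin{thm}[Moret-Bailly]\label{thm_mb}
	Let $R$ be an arithmetic ring. Let $\CN$ be an algebraic stack with affine diagonal that is smooth, surjective and of finite type over $\Spec R$. Suppose that $\CN_K$ is geometrically irreducible. Then $\CN(R')$ is nonempty, where $R'$ is the integral closure of $R$ in some finite extension of $K$.
\end{thm}

\subsection{Top cohomology of surfaces}
Let $S$ be a proper $k$-scheme of dimension at most two, and let $\CG$ be a coherent sheaf on $S$. For a closed point $p$ we have
\[H^2_p(\CG)=H^1(\Spec\CO_{S,p}\setminus\{p\},\CG).\]
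Suppose that $\CO_{S,p}$ has dimension two and that $x,y$ is a system of parameters. Then $u\in \CG_p$ defines a \v{C}ech class $[u/xy]$ in this group. We use the same symbol for its image in $H^2(S,\CG)$. Each element of $H^2_p(\CG)$ can be written as $[u/x^ay^a]$ for every sufficiently large $a$.

Changing $\CG$ on a finite set affects neither $H^2_p(\CG)$ nor $H^2(S,\CG)$. Indeed, if $j$ is the inclusion of the complement of that set, then the kernel and cokernel of $\CG\to j_*j^*\CG$ have finite support.

\begin{lem}\label{lem_top}
	\begin{enumerate}[label = \roman*)]
		\item Let $Z\subset S$ be a finite set of closed points that meets every two-dimensional irreducible component. Then $H^2(S\setminus Z,\CG)=0$, and there is an exact sequence
		\[H^1(S\setminus Z,\CG)\to \bigoplus_{z\in Z}H^2_z(\CG)\to H^2(S,\CG)\to 0.\]
		\item Suppose that $S$ is an integral surface. Let $U$ be a smooth dense open subset on which $\CG$ is locally free. Then $H^2(S,\CG)$ is spanned by the classes $[u/xy]$ with $p\in U$, $u\in\CG_p$ and $(x,y)=\fm_p$. Equivalently, it is spanned by the images of the groups $\Ext^2(k(p),\CG)$ for $p\in U$.
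	\end{enumerate}
\end{lem}
\begin{proof}
	The vanishing in i) follows by d\'evissage from Lichtenbaum's theorem \cite{Kle}: on a non-proper variety of dimension $n$, coherent cohomology vanishes in degree $n$. The sequence is then the sequence of local cohomology.

	For ii), a nonzero linear form on $H^2(S,\CG)$ corresponds by duality to a nonzero map $\psi:\CG\to\omega_S$. Since $\omega_S$ is torsion-free, there are $p\in U$ and $u\in \CG_p$ with $\psi(u)=dx\wedge dy$. The value of the linear form on $[u/xy]$ is the residue of $dx\wedge dy/xy$, which is nonzero.
\end{proof}

\subsection{Gluing along a blowup}\label{subsec_glue}
Let $S$ be a proper integral surface over $\Omega$. By Chow's lemma, in the form given in \cite[\S 2]{Con}, there is a nonzero ideal $I\subseteq \CO_S$ whose blowup $\pi:S'\to S$ is a projective surface. Put $J=I\CO_{S'}$. After replacing $I$ by a power, we have
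\begin{equation}\label{eq_chow}
	\pi_*J=I,\qquad R^1\pi_*J^m=0\quad\text{for all } m\geq 1.
\end{equation}
Let $Y\subset S$ and $Y'\subset S'$ be the subschemes defined by $I$ and $J$. They have dimension at most one, as do the fibers of $\pi$.

\begin{lem}\label{lem_glue}
	Let $T$ be a variety. Let $F'$ be a coherent sheaf on $S'\times T$ that is locally free near $Y'\times T$, and let $W$ be a vector bundle on $Y\times T$. Suppose given an isomorphism $F'|_{Y'\times T}\simeq\pi^*W$. Then
	\[F:=\pi_*F'\times_{\pi_*\pi^*W}W\]
	is locally free near $Y\times T$, and it restricts to $F'$ and $W$. If the given data come from a sheaf on $S\times T$ that is locally free near $Y\times T$, then $F$ is that sheaf.
\end{lem}
\begin{proof}
	The map $\CO_S\to\pi_*\CO_{S'}\times_{\pi_*\CO_{Y'}}\CO_Y$ is an isomorphism, because both sides are extensions of $\CO_Y$ by $I=\pi_*J$. This proves the last assertion. It also reduces the first to showing that the data are trivial near each point of $Y\times T$.

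	So assume that $W$ is free of rank $r$. Then $J^mF'/J^{m+1}F'$ is the pullback of $(J^m/J^{m+1})^{\oplus r}$. Its first direct image vanishes for $m\geq 1$, by \eqref{eq_chow} and because $R^2\pi_*=0$. By the theorem on formal functions, $R^1\pi_*(JF')$ vanishes along $Y\times T$. Hence, locally on $S\times T$, a basis of $W$ lifts to sections of $F'$. These form a basis along $Y'\times T$. Since $\pi$ is proper, they form a basis over a neighborhood of the given point.
\end{proof}

\subsection{Connecting vector bundles on a surface}

\begin{prop}\label{prop_connect}
	Let $S$ be a proper integral surface over $\Omega$, and let $U\subseteq S$ be smooth, open and dense. Let $V_0,V_1$ be vector bundles of the same rank $r\geq 2$ with trivial determinant. Then there are an irreducible variety $T$, points $\tau_0,\tau_1\in T$ and a $T$-flat coherent sheaf $F$ on $S\times T$ such that
	\begin{enumerate}[label = \roman*)]
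		\item each $F_\tau$ has projective dimension at most one and is locally free outside a finite set,
		\item $\det F$ is trivial, and
		\item $F_{\tau_i}$ is the kernel of a surjection from $V_i$ to the structure sheaf of a finite reduced subscheme of $U$.
	\end{enumerate}
\end{prop}
\begin{proof}
	We use the notation of \S\ref{subsec_glue}. We may assume that $U$ is disjoint from $Y$, and we regard it also as a subset of $S'$. Fix trivializations of $\det V_i$.

	\paragraph{Step 1: A family on $Y$.}
	The scheme $Y$ is projective, since it is proper of dimension at most one. Let $A_Y$ be a sum of $r-1$ copies of a sufficiently negative line bundle on $Y$. A general map $A_Y\to V_i|_Y$ is a subbundle, because matrices of size $r\times(r-1)$ drop rank in codimension two. The trivialization of $\det V_i$ identifies the quotient with $(\det A_Y)^{-1}$. Joining the two extension classes by a line, we obtain a vector bundle $W$ on $Y\times\AA^1$ with trivialized determinant, such that $W_i=V_i|_Y$ for $i=0,1$. Let $W'$ be its pullback to $Y'\times\AA^1$.

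	\paragraph{Step 2: Extensions on $S'$.}
	Let $A$ be a sum of $r-1$ copies of a sufficiently negative line bundle on $S'$, and put $L=(\det A)^{-1}$. We may assume that $H^1(Y',A^\vee\otimes W'_t)=0$ for all $t\in\AA^1$. We may also assume that $A^\vee\otimes\pi^*V_i$ is globally generated and separates first-order jets on $U$. A general map $A\to\pi^*V_i$ then degenerates along a finite reduced subscheme $Z_i\subset U$, and gives an exact sequence
	\begin{equation}\label{eq_ext}
		0\to A\to \pi^*V_i\to I_{Z_i}\otimes L\to 0.
	\end{equation}

	For a finite reduced $Z\subset U$, the group $\Ext^2(I_Z\otimes L,JA)$ is the cokernel of
	\[\bigoplus_{p\in Z}\Ext^2(k(p),JA\otimes L^{-1})\to H^2(S',JA\otimes L^{-1}).\]
	By Lemma \ref{lem_top} ii), we can enlarge $Z_0$ and $Z_1$ to sets $\widetilde Z_0,\widetilde Z_1\subset U$ of the same cardinality $n$ for which this group vanishes. Let $F'_i\subseteq\pi^*V_i$ be the preimage of $I_{\widetilde Z_i}\otimes L$ in \eqref{eq_ext}. It is the pullback of the kernel of a surjection $V_i\to\CO_{\widetilde Z_i}$.

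	\paragraph{Step 3: The parameter space.}
	Let $T_1$ be the variety of pairs $(t,\sigma)$, where $t\in\AA^1$ and $\sigma:A|_{Y'}\to W'_t$ is a subbundle. It is open in a vector bundle over $\AA^1$, hence irreducible. On $Y'\times T_1$, the bundle $W'$ is an extension of $L$ by $A$, where the quotient is identified using the trivialization of $\det W'$. Call the class of this extension $\eta$.

	Let $T_2$ be the variety of ordered $n$-tuples $Z$ of distinct points in $U$ such that $\Ext^2(I_Z\otimes L,JA)=0$. It is open in $U^n$, hence irreducible. For $Z\in T_2$, the restriction map
	\begin{equation}\label{eq_restr}
		\Ext^1(I_Z\otimes L,A)\to H^1(Y',A\otimes L^{-1})
	\end{equation}
	is surjective. All other groups $\Ext^j(I_Z\otimes L,A)$ vanish: for $j=0$ by negativity of $A\otimes L^{-1}$, and for $j=2$ by the definition of $T_2$ and because $\dim Y'\leq 1$. So the sources of \eqref{eq_restr} form a vector bundle on $T_2$, compatibly with base change.

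	The sheaf $F'_i$ determines a point of $T_1\times T_2$. Let $\tau_i$ be the corresponding point of $T_1\times T_2\times\AA^1$ with last coordinate $i$. Choose an affine open subset $T$ containing $\tau_0$ and $\tau_1$. Since $T$ is affine and \eqref{eq_restr} is surjective, there is a family $F'$ of extensions of $I_Z\otimes L$ by $A$ over $T$ whose class restricts to $\eta$ on $Y'\times T$ and equals that of $F'_i$ at $\tau_i$.

	The isomorphisms of extensions $F'|_{Y'\times T}\simeq W'$ form a torsor under the module $H^0(Y',A\otimes L^{-1})\otimes\CO(T)$. We can therefore choose one that is the given isomorphism at $\tau_0$ and $\tau_1$. Lemma \ref{lem_glue} now produces a sheaf $F$ satisfying i) and iii). The trivializations of $\det F'=\det A\otimes L$ and of $\det W$ agree on $Y'\times T$ by construction. Hence ii) follows from the last assertion of Lemma \ref{lem_glue}, applied to $\det F$.
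\end{proof}

\section{Moduli stacks of covers}\label{sec_moduli}
Throughout this section, $X$ is a proper flat $R$-scheme with fibers of dimension at most two, and $G$ is an $R$-flat coherent sheaf on $X$. We only consider ranks
\begin{equation}\label{eq_rank}
	r\geq 2+\max_{p\in X}\dim_{k(p)}G\otimes k(p).
\end{equation}

\subsection{Stacks of covers}

\begin{definition}\label{def_cover}
	Let $T$ be an $R$-scheme. A \emph{family of covers} of $G$ of rank $r$ over $T$ consists of
	\begin{enumerate}[label = \roman*)]
		\item a finitely presented $T$-flat sheaf $F$ on $X_T$ whose fibers have projective dimension at most one, have rank $r$, and are locally free outside a finite set,
		\item a surjection $\varphi:F\to G_T$, and
		\item an isomorphism $\delta:\det F\to\CO_{X_T}$.
	\end{enumerate}
	We write $\CM=\CM_r$ for the stack of such triples, and usually denote a triple just by $F$. We call it \emph{locally free} if the sheaf $F$ is.
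\end{definition}

\begin{lem}
	The stack $\CM$ is algebraic and locally of finite type over $R$, with affine diagonal. The locally free covers form an open substack.
\end{lem}
\begin{proof}
	The stack of flat families of coherent sheaves on $X$ has the first three properties \cite{Lie_Coh}. Locally write such a family as a quotient of a free sheaf. The kernel is flat over the base, and it is free at a point if and only if its restriction to the fiber is. Together with properness of $X$, this shows that i) and local freeness are open conditions. Since $G$ and $\CO_X$ are flat over $R$, the choices of a map $\varphi$ and of $\delta$ are represented by affine morphisms of finite type. Finally, surjectivity of $\varphi$ is an open condition.
\end{proof}

We write $\CM^{\sm}$ for the open substack on which $\CM\to\Spec R$ is smooth. If $F$ is a cover and $V$ is a vector bundle with trivialized determinant, then $F\oplus V$ denotes the cover whose map to $G$ is zero on $V$.

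For a family of covers, put $N=\ker\varphi$. This sheaf is flat over $T$ and commutes with base change. Near a point where $F$ is locally free, $N$ contains two members of a basis of $F$, by \eqref{eq_rank}. On the locus where $F$ is locally free we therefore have an exact sequence
\[0\to\fg\to\mathcal{H}om(F,N)\xrightarrow{\ \tr\ }\CO\to 0,\]
which defines $\fg$ and also commutes with base change. When $T$ is Noetherian, we extend $\fg$ arbitrarily to a coherent sheaf on $X_T$. For $F\in\CM(k)$, we put
\[\Ob(F):=H^2(X_k,\fg).\]
This space does not depend on the extension.

\subsection{Point modifications}\label{subsec_mod}
Let $F\in\CM(k)$.

\begin{definition}
	A \emph{datum} for $F$ is a tuple $(p,x,y,\ell)$, where
	\begin{enumerate}[label = \roman*)]
		\item $p\in X_k$ is a closed point at which $F$ is free and $\CO_p=\CO_{X_k,p}$ is Cohen--Macaulay of dimension two,
		\item $x,y$ is a system of parameters of $\CO_p$, and
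		\item $\ell:F_p\to\CO_p$ is a linear form with $\ell(N_p)=\CO_p$.
	\end{enumerate}
	Its \emph{length} is the length of $\CO_p/(x,y)$. A \emph{collection} is a finite set of data $(p_i,x_i,y_i,\ell_i)$ at distinct points. The associated \emph{modification} of $F$ is
	\[F'=\ker\Big(F\to\bigoplus_i\CO_{p_i}/(x_i,y_i)\Big).\]
\end{definition}

Given a datum, choose $e\in N_p$ with $\ell(e)=1$. Then
\begin{equation}\label{eq_split}
	F_p=\CO_p\,e\oplus\ker\ell,\qquad F'_p=(x,y)\,e\oplus\ker\ell.
\end{equation}
So $F'$ has projective dimension at most one and still surjects onto $G_k$. The determinants of $F$ and $F'$ agree away from finitely many points of depth two, hence everywhere. Thus $F'$ is again a cover. The same construction works in families, along subschemes that are finite and flat over the base and are locally cut out by two functions forming a regular sequence on the fibers.

Each datum gives a linear map
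\[o_i:N_{p_i}\cap\ker\ell_i\to\Ob(F),\qquad \nu\mapsto[\nu\otimes\ell_i/x_iy_i].\]

\begin{definition}
	A collection is \emph{spanning} if the images of the $o_i$ span $\Ob(F)$. It is \emph{sufficient} if it is spanning and remains so when any one datum is omitted.
\end{definition}

Both properties persist when data are added. The union of two spanning collections with disjoint supports is sufficient.

\begin{lem}\label{lem_rankone}
	If $F$ is free at $p$, then every element of $\fg_p$ is a sum of elements $\nu\otimes\ell$ with $\ell(N_p)=\CO_p$ and $\nu\in N_p\cap\ker\ell$.
\end{lem}
\begin{proof}
	Choose a basis $e_1,\ldots,e_r$ of $F_p$ with $e_1,e_2\in N_p$, and let $e_1^*,\ldots,e_r^*$ be the dual basis. We compute modulo the submodule formed by the sums in question. We have $e_1\otimes e_2^*\equiv 0$. For $j\geq 3$, we have
	\[e_1\otimes e_j^*=e_1\otimes(e_2^*+e_j^*)-e_1\otimes e_2^*\equiv 0.\]
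	Now let $\nu\in N_p$, and let $\ell$ be $e_1^*$ or $e_1^*+e_j^*$ with $j\neq 1$. Then $\nu-\ell(\nu)e_1$ lies in $N_p\cap\ker\ell$, so
	\[\nu\otimes\ell\equiv\ell(\nu)\,e_1\otimes\ell\equiv\ell(\nu)\,e_1\otimes e_1^*.\]
	These forms $\ell$ are a basis of $F_p^\vee$. Hence $u\equiv\tr(u)\,e_1\otimes e_1^*$ for every $u\in\Hom(F_p,N_p)$.
\end{proof}

\begin{lem}\label{lem_exist}
	For each integer $d\geq 1$, there is a sufficient collection for $F$ all of whose lengths are divisible by $d$.
\end{lem}
\begin{proof}
	It is enough to find such a spanning collection away from a given finite set. Suppose that the data chosen so far do not span. On each two-dimensional component of $X_k$, pick a new Cohen--Macaulay point at which $F$ is free. By Lemma \ref{lem_top} i), some class $[u/x^ay^a]$ at one of these points lies outside the span. We may take $a$ divisible by $d$. By Lemma \ref{lem_rankone}, we may also take $u=\nu\otimes\ell$. Adding the datum $(p,x^a,y^a,\ell)$ then enlarges the span, and its length is divisible by $a^2$. The process stops because $\Ob(F)$ is finite-dimensional.
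\end{proof}

On integral fibers, data of length one are enough, and their number can be bounded uniformly. Let $T$ be a Noetherian $R$-scheme such that the fibers of $X_T$ are geometrically integral surfaces, and let $F\in\CM(T)$. Let $X_T^\circ$ be the open set on which $X_T\to T$ is smooth and both $F$ and $G_T$ are locally free. It is dense in each fiber.

Call a datum on a geometric fiber \emph{simple} if $p\in X_T^\circ$ and $(x,y)=\fm_p$. The modification and the image of $o$ then depend only on $p$ and on the one-dimensional quotient of $F\otimes k(p)$ defined by $\ell$. Let
\[T_n\to T\]
be the scheme of $n$-tuples of such pairs, with distinct points $p$. It is smooth over $T$ with geometrically irreducible fibers, and modification defines a morphism $T_n\to\CM$. We call the resulting covers \emph{simple $n$-modifications}.

\begin{lem}\label{lem_uniform}
	The sufficient collections form an open subset $T_n^{\suf}\subseteq T_n$. For all large $n$, it surjects onto $T$.
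\end{lem}
\begin{proof}
	Let $f:X_T\to T$ be the projection. The coherent sheaf $R^2f_*\fg$ commutes with base change, as it is the top direct image. Its geometric fibers are the spaces $\Ob(F_t)$. Local cohomology along the tautological sections over $T_n$ assembles the $o_i$ into maps from vector bundles to the pullback of $R^2f_*\fg$. Hence spanning is an open condition, and so is sufficiency.

	The images of the $T_n^{\suf}$ in $T$ are open and increase with $n$. They cover $T$ by Lemma \ref{lem_top} ii) and Lemma \ref{lem_rankone}. Since $T$ is quasi-compact, one of them is all of $T$.
\end{proof}

\subsection{Smoothness}

\begin{prop}\label{prop_smooth}
	Let $F'$ be the modification of $F\in\CM(k)$ along a sufficient collection.
	\begin{enumerate}[label = \arabic*)]
		\item The point $F'$ lies in $\CM^{\sm}$.
		\item If $F$ is locally free, then $F'$ is in the closure of the locus of locally free covers in $\CM_k$.
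	\end{enumerate}
\end{prop}
\begin{proof}
	Let $B'\to B$ be a surjection of Artin local $R$-algebras with residue field $k$, whose kernel $(\epsilon)$ is isomorphic to $k$. For 1), we must lift a given deformation of $F'$ from $B$ to $B'$. Let $Z\subset X_k$ be a finite set that contains the $p_i$ and all points where $F$ is not free, and that meets each two-dimensional component. On $X_k\setminus Z$ we have $F'=F$.

	\paragraph{Step 1: Local lifts.}
	Near any point, the given deformation has a resolution by an injective matrix $\CO^a\to\CO^b$. Lift this matrix and the map $\CO^b\to G_B$ to $B'$. The composite takes values in $\epsilon G_{B'}\simeq G_k$. As $\CO^b\to G_k$ is surjective, we can change the matrix by a multiple of $\epsilon$ so that the composite vanishes. The cokernel is flat over $B'$, because the matrix is injective on $X_k$. We lift $\delta$ arbitrarily. Thus lifts exist locally.

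	\paragraph{Step 2: Lifts away from $Z$.}
	On $X_k\setminus Z$, any two lifts are locally isomorphic. To see this, first identify the underlying free sheaves. The two maps to $G_{B'}$ then differ by $\epsilon$ times a map $F\to G_k$. This map factors through $\varphi$, so the difference is removed by an automorphism congruent to the identity modulo $\epsilon$. The remaining difference between the trivializations of the determinant is removed by an automorphism $1+\epsilon u$ with $u\in\mathcal{H}om(F,N)$, since the trace is surjective. The automorphisms of a lift are the maps $1+\epsilon u$ with $u\in\fg$.

	The obstruction to a lift on $X_k\setminus Z$ therefore lies in $H^2(X_k\setminus Z,\fg)$, which is zero by Lemma \ref{lem_top}. The isomorphism classes of lifts form a torsor under $H^1(X_k\setminus Z,\fg)$.

	Choose such a lift, and also a lift over the local ring at each $z\in Z$. On the punctured spectrum at $z$, the two differ by a class $c_z\in H^2_z(\fg)$. If all $c_z$ vanish, the lifts glue. By Lemma \ref{lem_top} i), we can make them vanish by changing the lift on $X_k\setminus Z$, provided that
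	\begin{equation}\label{eq_sum}
		\sum_{z\in Z}c_z=0\quad\text{in }\Ob(F).
	\end{equation}

	\paragraph{Step 3: Changing the lift at $p_i$.}
	We drop the index $i$. By \eqref{eq_split}, the module $F'_p$ is generated by $\alpha=xe$, $\beta=ye$ and a basis of $\ker\ell$, with the single relation $y\alpha-x\beta$. The chosen local lift is thus the quotient of a free module of rank $r+1$ by one element $\rho$ that lifts $y\alpha-x\beta$.

	Let $\nu\in N_p\cap\ker\ell$. Replace $\rho$ by $\rho+\epsilon\nu$, and keep the map from the free module to $G_{B'}$ and the unit defining $\delta$. Since $\varphi(\nu)=0$, this gives another local lift. Where $y$ is invertible, the substitution $\alpha\mapsto\alpha+\epsilon\nu/y$ identifies the old lift with the new one. Where $x$ is invertible, so does $\beta\mapsto\beta-\epsilon\nu/x$. Both substitutions have determinant one and commute with the map to $G_{B'}$. On the overlap, they differ by
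	\[1+\epsilon\,\frac{\nu\otimes\ell}{xy}.\]
	Hence the sum in \eqref{eq_sum} changes by $\pm o(\nu)$. As the collection is spanning, we can achieve \eqref{eq_sum}. This proves 1).

	\paragraph{Step 4: Deforming to a vector bundle.}
	Now suppose that $F$ is locally free. Consider the $k$-vector space of tuples $(\nu_i)$ with $\sum o_i(\nu_i)=0$. For each $i$, the module $N_{p_i}\cap\ker\ell_i$ contains an element outside $\fm_{p_i}F_{p_i}$, by \eqref{eq_rank}. It extends to such a tuple, since the other data are spanning. A general linear combination of these tuples has $\nu_i\notin\fm_{p_i}F_{p_i}$ for all $i$.

	Apply Steps 2 and 3 to the trivial deformation over $k[\epsilon]$, using this tuple. We get a first-order deformation of $F'$ whose relation at $p_i$ is $y_i\alpha-x_i\beta+\epsilon\nu_i$. By 1), it extends to a point $\mathcal{F}\in\CM(k[[t]])$. The $r$-th Fitting ideal $\mathfrak{a}$ of $\mathcal{F}$ at $p_i$ satisfies $\mathfrak{a}+(t^2)=(x_i,y_i,t)$, so $t\in\mathfrak{a}$. Thus, near $p_i$, the sheaf $\mathcal{F}$ is locally free outside the closed fiber. It is locally free near all other points of the closed fiber. Since $X$ is proper, the generic fiber of $\mathcal{F}$ is locally free.
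\end{proof}

\subsection{Components of the smooth locus}\label{subsec_comp}
Assume now that $X_K$ is a geometrically integral surface, and let $\Omega$ be an algebraically closed field containing $K$.

Let $F\in\CM(\Omega)$. For $n$ large, the scheme $T_n$ attached to $T=\Spec\Omega$ is irreducible, and its open subset mapping to $\CM^{\sm}$ is nonempty by Lemma \ref{lem_uniform} and Proposition \ref{prop_smooth}. So the following makes sense.

\begin{definition}
	For a sufficiently negative integer $\chi$, put $n=\chi(F)-\chi$. We denote by $\CN(F,\chi)$ the connected component of $\CM^{\sm}$ that contains all simple $n$-modifications of $F$ lying in $\CM^{\sm}$. We write $F_1\sim F_2$ if $\CN(F_1,\chi)=\CN(F_2,\chi)$ for all sufficiently negative $\chi$.
\end{definition}

\begin{lem}\label{lem_equiv}
	We have $F_1\sim F_2$ in each of the following cases.
	\begin{enumerate}[label = \roman*)]
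		\item $F_2$ is a simple $m$-modification of $F_1$ for some $m$.
		\item $F_1$ and $F_2$ are members of a family of covers over an irreducible variety $T$.
	\end{enumerate}
\end{lem}
\begin{proof}
	In case i), a simple $n$-modification of $F_2$ is a simple $(n+m)$-modification of $F_1$. In case ii), the Euler characteristic is constant on $T$. For large $n$, the scheme $T_n^{\suf}$ is irreducible and surjects onto $T$. It maps to $\CM^{\sm}$, and hence to a single connected component.
\end{proof}

\begin{prop}\label{prop_stable}
	Let $V_1,V_2\in\CM_r(\Omega)$ be locally free. Then $V_1\oplus\CO^r\sim V_2\oplus\CO^r$ in $\CM_{2r}$.
\end{prop}
\begin{proof}
	Write $\varphi_1,\varphi_2$ for the maps to $G_\Omega$. Two trivializations of a determinant differ by a scalar, so by Lemma \ref{lem_equiv} ii) we may ignore them.

	Apply Proposition \ref{prop_connect} to the bundles $\CO^r$ and $V_2$, with $U=X_\Omega^\circ$, and add the cover $V_1$ to the resulting family. Lemma \ref{lem_equiv} gives
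	\[\big(V_1\oplus\CO^r,(\varphi_1,0)\big)\sim\big(V_1\oplus V_2,(\varphi_1,0)\big).\]
	The maps $(\varphi_1,t\varphi_2)$ are surjective for all $t\in\AA^1$. Hence the right hand side is equivalent to $(V_1\oplus V_2,(\varphi_1,\varphi_2))$. This last cover is symmetric in $V_1$ and $V_2$.
\end{proof}

\section{The resolution property}\label{sec_res}

\subsection{Reduction to integral points}

\begin{lem}\label{lem_reduce}
	Let $X$ be as in \S\ref{sec_moduli}. Suppose that for each $R$-flat coherent sheaf $G$ on $X$, there is a locally free cover of $G$ over some finite faithfully flat $R$-algebra $R'$. Then $X$ has the resolution property.
\end{lem}
\begin{proof}
	Let $V\to G_{R'}$ be such a cover, and let $q:X_{R'}\to X$ be the projection. Then $q_*V$ is a vector bundle that surjects onto $G\otimes_RR'$. Since $R$ is a direct summand of $R'$, it surjects onto $G$.

	This applies to all ideal sheaves, as $X$ is flat over $R$. Now let $\CG$ be any coherent sheaf. A section of $\CG$ over an open set with complement $V(I)$ extends to a map $I^m\to\CG$ for some $m$. So $\CG$ is a quotient of a finite sum of ideal sheaves.
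\end{proof}

The resolution property passes to open and closed subschemes. By Nagata's theorem \cite{Con}, the scheme $X$ in Theorem \ref{thm_local} or Theorem \ref{thm_main} is open and schematically dense in a proper $R$-scheme. The latter is again flat. Its generic fiber has the same dimension as $X_K$, and is geometrically integral if $X_K$ is. In both theorems we may therefore assume that $X$ is proper. After taking a product with a projective space, we may also assume that $\dim X_K=2$.

\subsection{Henselian bases}\label{subsec_local}
Let $X$ and $G$ be as in \S\ref{sec_moduli}.

\begin{prop}\label{prop_fiber}
	Let $b$ be a point of $\Spec R$. For all large $r$, the stack $\CM_r^{\sm}$ contains a locally free cover lying over $b$.
\end{prop}
\begin{proof}
	Let $k$ be an algebraic closure of $k(b)$. By Theorem \ref{thm_gross}, there is a surjection $V\to G_k$ from a vector bundle, which we may take to have constant rank. Adding $(\det V)^{-1}$ and trivial summands, we obtain a locally free cover of any large rank. Modify it along a sufficient collection, which exists by Lemma \ref{lem_exist}. The claim now follows from the two parts of Proposition \ref{prop_smooth}, because $\CM^{\sm}$ is open.
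\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
	By Proposition \ref{prop_fiber}, the locally free covers in $\CM_r^{\sm}$ form a smooth $R$-stack with nonempty closed fiber when $r$ is large. A smooth chart has a point over a finite separable extension of the residue field. Since $R$ is henselian, this point lifts to a finite \'etale extension of $R$. We conclude by Lemma \ref{lem_reduce}.
\end{proof}

\subsection{Lifting modifications}
From now on, $R$ is an arithmetic ring and $X_K$ is a geometrically integral surface. For a closed point $b\in\Spec R$, let $O_b$ be the completion of the strict henselization of $R$ at $b$. Its residue field $k_b$ is algebraically closed. Let $\Omega_b$ be an algebraic closure of its fraction field.

\begin{lem}\label{lem_lift}
	Let $V\in\CM(O_b)$ be locally free. Suppose that $V_{k_b}$ has a sufficient collection of total length $n$, and that $\CN:=\CN(V_{\Omega_b},\chi(V_{\Omega_b})-n)$ is defined. Then $\CN$ contains a locally free cover lying over $b$.
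\end{lem}
\begin{proof}
	We omit the index $b$. Let $(p,x,y,\ell)$ be one of the data. Lift $x,y$ and $\ell$ to a neighborhood of $p$ in $X_O$.

	We can arrange that $(x,y)$ is generically \'etale as a map to $\AA^2$. Indeed, the generic fiber is geometrically integral, so there are functions $x',y'$ near $p$ with $dx'\wedge dy'\neq 0$. Then $d(x+cx')\wedge d(y+cy')$ is a nonzero polynomial in $c$, and we choose $c\in\fm_O$ that is not a root.

	The points of the generic fiber of this neighborhood that lie outside $X_O^\circ$, or at which $(x,y)$ is not \'etale, form a set of dimension at most one. Its image in $\AA^2$ is not dense, whereas $\fm_O\times\fm_O$ is Zariski dense. After subtracting constants in $\fm_O$ from $x$ and $y$, we may thus assume that the generic fiber of $V(x,y)$ is \'etale and contained in $X_O^\circ$. None of these changes affects the datum on the closed fiber.

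	The functions $x,y$ form a regular sequence on the closed fiber at $p$. So $V(x,y)$ is flat and quasi-finite over $O$ at $p$. Since $O$ is henselian, its localization $C_p$ at $p$ is a closed subscheme of $X_O$ that is finite and flat over $O$. Its degree is the length of the datum. The $C_p$ for different data are disjoint, and $\ell$ maps $N$ onto $\CO_{C_p}$.

	Hence $F=\ker(V\to\bigoplus_p\CO_{C_p})$ is a point of $\CM(O)$. Its closed fiber is the given modification, so $F$ maps to $\CM^{\sm}$ by Proposition \ref{prop_smooth} 1). Its geometric generic fiber is a simple $n$-modification of $V_\Omega$, so $F$ maps to $\CN$. Now apply Proposition \ref{prop_smooth} 2).
\end{proof}

A non-reduced fiber may have no data of length one. The next observation takes their place.

\begin{lem}\label{lem_length}
	For each closed point $b$, there is an integer $d_b\geq 1$ such that every cover over $k_b$ has data of length $d_b$ at infinitely many points.
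\end{lem}
\begin{proof}
	Choose an irreducible affine open subset of $X_{k_b}$ that is Cohen--Macaulay of dimension two, and a finite map from it to $\AA^2$. At each closed point, the translated coordinates of $\AA^2$ give a system of parameters. The colengths are bounded, so one value occurs infinitely often. A suitable $\ell$ exists wherever the cover is free, by \eqref{eq_rank}.
\end{proof}

\subsection{Application to arithmetic threefolds}\label{subsec_global}

\begin{proof}[Proof of Theorem \ref{thm_main}]
	Let $G$ be an $R$-flat coherent sheaf on $X$. We verify the hypothesis of Lemma \ref{lem_reduce}.

	By Theorem \ref{thm_gross}, there is a locally free cover $P$ of $G$ over $K$. Choose a dense open subset $T\subseteq\Spec R$ such that $P$ extends to a locally free cover over $T$ and the fibers of $X_T$ are geometrically integral. Let $\Delta$ be the finite complement of $T$.

	For each $b\in\Delta$, Proposition \ref{prop_fiber} and Hensel's lemma give a locally free cover $V_b$ over $O_b$. Adding trivial summands, we may assume that $P$ and the $V_b$ all have the same rank $s$. Put $d=\prod_{b\in\Delta}d_b$, and define
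	\[P^\sharp=(P\oplus\CO^s)^{\oplus d},\qquad V_b^\sharp=(V_b\oplus\CO^s)^{\oplus d}.\]
	We regard these as covers of rank $r=2sd$, using the given map to $G$ on the first summand and zero on the others. Their fiberwise Euler characteristics are divisible by $d$. Proposition \ref{prop_stable}, applied to $P^{\oplus d}$ and $V_b^{\oplus d}$, shows that $P^\sharp\sim V_b^\sharp$ over $\Omega_b$.

	Let $\chi$ be a sufficiently negative multiple of $d$, and put $n=\chi(P^\sharp)-\chi$. Consider the scheme $T_n^{\suf}$ attached to $P^\sharp\in\CM_r(T)$. By Lemma \ref{lem_uniform}, it surjects onto $T$. It is irreducible, so it maps to a single connected component $\CN$ of $\CM_r^{\sm}$. We have $\CN=\CN(P^\sharp_\Omega,\chi)$ for every $\Omega\supseteq K$. As $\Delta$ is finite, we may also assume that
	\[\CN=\CN\big((V_b^\sharp)_{\Omega_b},\chi\big)\quad\text{for all }b\in\Delta.\]

	\paragraph{Claim 1:} The stack $\CN_K$ is geometrically irreducible.

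	The stack $\CN$ is connected and smooth over $R$, hence irreducible. So $\CN_K$ is connected, and the Galois group of $K$ acts transitively on its geometric connected components. The generic fiber of $T_n^{\suf}$ is a geometrically irreducible $K$-scheme mapping to $\CN_K$. It singles out a component fixed by the Galois group. Thus there is only one component, and it is irreducible by smoothness.

	\paragraph{Claim 2:} The stack $\CN$ contains a locally free cover over each closed point $b$ of $\Spec R$.

	If $b\in T$, then $P^\sharp_{k_b}$ has a sufficient collection of $n$ simple data. We apply Lemma \ref{lem_lift} to $P^\sharp_{O_b}$.

	Suppose that $b\in\Delta$. By Lemma \ref{lem_exist}, the closed fiber of $V_b^\sharp$ has a sufficient collection whose total length $m_b$ is divisible by $d$. This collection is chosen independently of $\chi$, so we may assume that $\chi(V_b^\sharp)-\chi\geq m_b$. The difference of these two numbers is divisible by $d$, and hence by $d_b$. By Lemma \ref{lem_length}, we can add data until the total length is exactly $\chi(V_b^\sharp)-\chi$. We then apply Lemma \ref{lem_lift} to $V_b^\sharp$.

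	\medskip
	Let $\CN^\circ\subseteq\CN$ be the open substack of locally free covers. The smooth map $\CN^\circ\to\Spec R$ is open, so by Claim 2 it is surjective. Some quasi-compact open substack of $\CN^\circ$ still surjects onto $\Spec R$. By Claim 1, it satisfies the hypotheses of Theorem \ref{thm_mb}. We obtain a locally free cover of $G$ over the integral closure $R'$ of $R$ in a finite extension of $K$. Since $R'$ is finite and faithfully flat over $R$, Lemma \ref{lem_reduce} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_normal}]
	We may assume that $X$ is connected, hence integral. Let $K$ be the algebraic closure of $\mathbb{Q}$ in the function field of $X$. It is a number field. By normality, its ring of integers $R$ consists of regular functions on $X$. Then $X$ is separated, flat and of finite type over $R$, and $X_K$ is geometrically integral of dimension at most two. So Theorem \ref{thm_main} gives the resolution property. The last assertion follows from Totaro's theorem \cite[Theorem 1.1]{Tot}: a normal Noetherian scheme has the resolution property if and only if it is the quotient of a quasi-affine scheme by a free action of some $\operatorname{GL}_n$.
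\end{proof}

\end{document}
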